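\documentclass[11pt]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\QZ}{{\mathbb Q}/{\mathbb Z}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\calY}{{\mathcal Y}}
\newcommand{\ku}{\mathit{ku}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\topic}[1]{\par\refstepcounter{equation}\medskip
  \noindent{\bf\theequation. #1.}}

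\begin{document}

\title[Commuting pairs and generic crossed products]
{Commuting pairs and the rationality of generic crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a new obstruction to the retract rationality of fields of
invariants of finite groups over $\bbC$. It is read off from the
commuting pairs of the group, and it can be non-zero when the unramified
Brauer group vanishes. We use it to show that the center of the generic
$\bbZ/n\times\bbZ/n$-crossed product is not retract rational for any
$n\ge3$, and that all multiplicative invariant fields of a finite group
are retract rational if and only if its Sylow subgroups are cyclic. We
also show that Noether's problem has a negative answer for the five
groups of order $64$ left open by Chu, Hu, Kang and Kunyavski\u{\i}.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

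Fields of invariants are most often shown to be irrational by computing
their unramified Brauer group. For linear and multiplicative actions of a
finite group, it consists of the cohomology classes of degree two that
vanish on all bicyclic subgroups \cite{bogomolov, saltman90}. It is
therefore zero when the group is itself bicyclic, and several old
rationality questions have stalled at this point. In this paper we
introduce a different obstruction, which comes from torsion in cohomology
of degree four, and use it to answer three such questions.

We first fix some notation. The base field is $\bbC$, and $G$ is a finite
group. We write $\bbC(G)$ for the field of invariants of the regular
representation of $G$. If $M$ is a $G$-lattice, then $\bbC(M)$ is the
field of fractions of its group algebra, and $\bbC(M)^G$ is called a
\emph{multiplicative invariant field}. A function field is \emph{retract
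rational} if it has a model which is a retract of an open subset of an
affine space. Rational and stably rational fields are retract rational.

Let $I\subset\bbZ[G]$ be the augmentation ideal, and let $M_G$ be the
kernel of the map $\bbZ[G\times G]\lra I$, $(g,h)\mapsto g-h$. The exact
sequence
\[ 0\lra M_G\lra\bbZ[G\times G]\lra\bbZ[G]\lra\bbZ\lra0 \]
defines a class in $H^2(G,M_G)$, and hence a $G$-crossed product with
maximal subfield $\bbC(M_G)$. This is the \emph{generic $G$-crossed
product}. Its center is
\[ Z_G=\bbC(M_G)^G\,. \]
Any other free presentation of $I$ gives a stably isomorphic field. The
rationality problem for $Z_G$ goes back to Snider \cite{snider}, who
solved it affirmatively for the Klein four-group, and to Saltman's work
on lifting algebras over local rings \cite{saltman84, saltman87}. It is
known that $Z_G$ is retract rational if all Sylow subgroups of $G$ are
cyclic, and that it is not if some Sylow subgroup fails to be bicyclic.
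Our first result concerns the range in between.

\begin{thm}\label{thm1}
Let $P$ be a non-cyclic Sylow $p$-subgroup of $G$. If $Z_G$ is retract
rational, then $P\simeq\bbZ/p^a\times\bbZ/p$ for some $a\ge1$, and the
action of $N_G(P)$ on $\Lambda^2P\simeq\bbF_p$ defines a surjection
$N_G(P)\lra\bbF_p^*$.
\end{thm}

\begin{cor}\label{cor1}
{\upshape(a)} If $G=\bbZ/n\times\bbZ/n$ with $n\ge3$, then $Z_G$ is not
retract rational.

\smallskip
{\upshape(b)} If $G$ has odd order, then $Z_G$ is retract rational if and
only if all Sylow subgroups of $G$ are cyclic.
\end{cor}

Both statements are proved in Section~\ref{sect.crossed}.

The same gap between cyclic and bicyclic groups occurs for general
lattices. Barge \cite{barge89} showed that the unramified Brauer group of
$\bbC(M)^G$ vanishes for every $M$ if and only if the Sylow subgroups of
$G$ are bicyclic. Kang \cite[Theorem~6.6]{kang} showed that all these
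fields are retract rational if the Sylow subgroups are cyclic. The
converse of Kang's theorem was known provided one also allows
\emph{twisted} multiplicative actions \cite{barge97}. We show in
Section~\ref{sect.mult} that no twisting is needed.

\begin{thm}\label{thm2}
The following conditions on $G$ are equivalent.
\begin{itemize}
\item[\upshape(a)] All Sylow subgroups of $G$ are cyclic.
\item[\upshape(b)] $\bbC(M)^G$ is retract rational for every $G$-lattice
$M$.
\item[\upshape(c)] $\bbC(A\rtimes G)$ is retract rational for every
finite $G$-module $A$.
\end{itemize}
\end{thm}

Chu, Hu, Kang and Kunyavski\u{\i} \cite{chkk} decided whether $\bbC(G)$
is rational for all groups of order $64$ except five. These have numbers
$241$ to $245$ in the library of small groups, and their unramified
Brauer groups are trivial; see also \cite[Section~3]{hoshi}. We treat
them in Section~\ref{sect.64}.

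\begin{thm}\label{thm3}
If $G$ is one of these five groups of order $64$, then $\bbC(G)$ is not
retract rational.
\end{thm}

All three theorems follow from one criterion, which uses the following
notion.

\begin{defn}\label{def.pairing}
A \emph{pairing} on a group $G$ is a function $\varphi$ from the set of
commuting pairs of elements of $G$ to $\QZ$, such that
\begin{itemize}
\item[(P1)] $\varphi(g,\,\cdot\,)\colon C_G(g)\lra\QZ$ is a homomorphism
for every $g\in G$;
\item[(P2)] $\varphi(g,g)=0$ and $\varphi(h,g)=-\varphi(g,h)$;
\item[(P3)] $\varphi$ is invariant under simultaneous conjugation.
\end{itemize}
\end{defn}

A commuting pair $(g,h)$ is a homomorphism $\bbZ^2\lra G$, so it
determines a class $g\wedge h\in H_2(G,\bbZ)$. Every
$\beta\in H^2(G,\QZ)$ thus defines a pairing
$(g,h)\mapsto\beta(g\wedge h)$. Its value is the commutator of lifts of
$g$ and $h$ to the central extension given by $\beta$. We call such
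pairings \emph{cohomological}.

\begin{thm}\label{thm4}
If $\bbC(G)$ is retract rational, then every pairing on $G$ is
cohomological.
\end{thm}

By Bogomolov's theorem \cite{bogomolov}, the kernel $B_0(G)$ of the map
from $H^2(G,\QZ)$ to the group of pairings is the unramified Brauer group
of $\bbC(G)$. Theorem~\ref{thm4} says that the cokernel of this map is
also an obstruction. The proof occupies
Sections~\ref{sect.torsion}--\ref{sect.criterion}. A pairing gives a
torsion class in $H^4(X,\bbZ)$, where $X$ is a smooth projective model of
the quotient. If $X$ is retract rational, this class comes from a torsion
element of topological $K$-theory. On the other hand, the equivariant
$K$-theory of a representation has no torsion. Comparing these two facts
forces the pairing to be cohomological.

Several of our ingredients have a history. Conditions (P1)--(P3) are
those satisfied by Vafa's discrete torsion phases \cite{vafa}. The use of
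disconnected ramification to produce torsion in cohomology is due to
Artin and Mumford \cite{am}. Testing a class against a cohomology theory
with push-forward maps is the method of Atiyah and Hirzebruch \cite{ah}.
Proposition~\ref{prop.torsion} is modeled on the use of that method by
Benoist and Ottem \cite{bo} in their study of strong coniveau. The
discrepancy between $K$-theory and integral motives of resolved quotients
appears in the recent preprint \cite{fec}, and birational invariants
built from connective $K$-theory are studied in \cite{higher}; we do not
use the results of either. Earlier counterexamples to Noether's problem
with $B_0(G)=0$ were found by means of unramified cohomology of degree
three \cite{peyre, hky}.

\section{Preliminaries}

Here we collect the standard facts that we need. Varieties carry the
classical topology, and $H^j(\,\cdot\,)$ has coefficients in $\QZ$ unless
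others are shown. Borel equivariant cohomology is denoted by $H_G^j$. We
write $\partial$ for the connecting map of a pair of spaces, and $\delta$
for the Bockstein map $H^j(\,\cdot\,)\lra H^{j+1}(\,\cdot\,,\bbZ)$. The
image of $\delta$ consists of torsion classes. If $A$ is an abelian
group, then $H_2(A,\bbZ)=\Lambda^2A$, so we may identify $H^2(A)$ with
the group of pairings on $A$.

\topic{Retract rationality}\label{prel.retract}
Retract rationality depends only on the stable isomorphism class of a
field \cite[Proposition~3.6]{saltman84}. By the no-name lemma,
$\bbC(V)^G$ is stably isomorphic to $\bbC(G)$ for every faithful
representation $V$. If $\bbC(G)$ is retract rational, then $B_0(G)=0$.

Let $X$ be a smooth projective variety whose function field is retract
rational. By \cite[Proposition~1.4 and Lemme~1.5]{ctp}, $X$ has a
\emph{decomposition of the diagonal}: in the Chow group of $X\times X$,
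\begin{equation}\label{e.diagonal}
[\Delta_X]=[X\times\{\mathrm{pt}\}]+\sum_i n_i[T_i]\,,
\end{equation}
where $n_i\in\bbZ$ and the $T_i$ are irreducible subvarieties which do
not dominate the first factor.

\topic{Residues}\label{prel.res}
Let $X$ be a smooth variety or a polydisc. If $C\subset X$ is a closed
analytic subset of codimension at least $c$, then
$H^j(X,X\setminus C)=0$ for $j<2c$. Now let $R\subset X$ be a divisor
with simple normal crossings, and let $R^\circ=R\setminus\Sing R$. The
Thom isomorphism and the sequence of a triple give an exact sequence
\begin{equation}\label{e.res}
0\lra H^3(X,X\setminus R)\stackrel{\res}{\lra}H^1(R^\circ)
\lra H^4(X,X\setminus\Sing R)\,.
\end{equation}
The vanishing statement and \eqref{e.res} also hold in equivariant
cohomology. We will use three properties of $\res$.

\smallskip
(R1) The last group in \eqref{e.res} is a sum of copies of $\QZ$, one for
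each irreducible component of $\Sing R$. Near a general point of such a
component, let $R_i$ and $R_j$ be the two branches of $R$. Let
$\ell_{ij}$ be a small positive loop in $R_i$ around $R_j$. A class
$\chi\in H^1(R^\circ)$ lies in the image of $\res$ if and only if
$\chi(\ell_{ij})+\chi(\ell_{ji})=0$ for every component of $\Sing R$.

\smallskip
(R2) If $\beta\in H^2(X\setminus R)$ and $\ell$ is a loop in $R^\circ$,
then $\res(\partial\beta)(\ell)$ is the value of $\beta$ on the torus of
small normal circles along $\ell$. We fix the sign of $\res$ so that the
normal circle comes first in the orientation of this torus.

\smallskip
(R3) If a map pulls a component of $R^\circ$ back to $e$ times a smooth
divisor, then it multiplies the Thom class, and hence the residue, by
$e$.

\topic{Topological $K$-theory}\label{prel.K}
We write $K$ for complex $K$-theory, $K_G$ for its equivariant version
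\cite{segal}, and $\ku$ for connective $K$-theory. There are natural maps
\[ H^{2j}(\,\cdot\,,\bbZ)\longleftarrow\ku^{2j}(\,\cdot\,)
\lra K^0(\,\cdot\,)\,, \]
which are multiplicative and preserve Thom classes of complex vector
bundles.

\smallskip
(K1) The map $\ku^4\lra K^0$ is injective on every finite CW pair.
Indeed, it is represented by the inclusion $BSU\lra BU$, which has a left
homotopy inverse.

\smallskip
(K2) Let a finite abelian group $A$ act on a smooth projective toric
variety $C$ through the torus. Then $K_A^1(C)=0$ and $K_A^0(C)$ is
torsion-free, because the Bia{\l}ynicki-Birula decomposition paves $C$ by
representations of $A$. For any representation $V$ of $G$, the group
$K_G^0(\bbP(V))$ is a free module over the representation ring
\cite{segal}, so it is also torsion-free.

\smallskip
(K3) Fix a closed $5$-connected manifold $\calE$ with a free smooth
$G$-action, for instance a Stiefel manifold. For a $G$-space $Y$ put
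$Y_\calE=(Y\times\calE)/G$. This space computes $H_G^j(Y)$ for $j\le4$,
with any coefficients, and likewise for pairs.

Let $\pi\colon Y'\lra Y$ be an equivariant morphism of smooth projective
$G$-varieties. The Pontryagin--Thom construction defines Gysin maps
$\pi_*$ in $K_G$. It also defines them in $\ku$, in $K$ and in ordinary
cohomology for the map $Y'_\calE\lra Y_\calE$. These Gysin maps commute
with the two natural maps above, with the map
$K_G(Y)\lra K(Y_\calE)$, and with $\delta$. Suppose $\pi$ is an
isomorphism over a $G$-stable open set $Y^\circ$, and $S\subset Y^\circ$
is a finite $G$-set. Then the same holds for the groups relative to $S$,
and a cohomology class $a$ and its image $\pi_*a$ have the same
restriction to $(Y^\circ,S)$.

\section{Torsion classes of degree four}\label{sect.torsion}

A smooth projective rational variety can have torsion in $H^4$, as one
sees by blowing up an Enriques surface. The next proposition shows that
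such torsion is always accounted for by torsion in $K$-theory.

\begin{prop}\label{prop.torsion}
Let $X$ be a smooth projective variety with a decomposition of the
diagonal, and let $x\in H^4(X,\bbZ)$ be a torsion class. Then $x$ lifts
to a class $\kappa\in\ku^4(X)$ whose image in $K^0(X)$ is torsion.
\end{prop}

\begin{proof}
In the notation of \eqref{e.diagonal}, let $f_i\colon D_i\lra X$ be a
resolution of singularities of the image of $T_i$ in the first factor.
Let $c_i\ge1$ be the codimension of this image. The variety $T_i$ lifts
birationally to a subvariety $T_i'\subset D_i\times X$.

Let both sides of \eqref{e.diagonal} act on $x$, as correspondences from
the second factor to the first. The term $X\times\{\mathrm{pt}\}$ acts by
zero, so
\[ x=\sum_i f_{i*}(y_i)\,,\qquad
y_i=n_i[T_i']^*x\in H^{4-2c_i}(D_i,\bbZ)\,. \]
Each $y_i$ is torsion. In particular $y_i=0$ if $c_i\ge2$, and we discard
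these terms. If $c_i=1$, then $y_i=c_1(L_i)$ for a topological line
bundle $L_i$ on $D_i$. The Euler class $e(L_i)\in\ku^2(D_i)$ maps to
$y_i$ in cohomology and to $1-[L_i^{-1}]$ in $K^0(D_i)$. The latter
element has zero Chern character, so it is torsion. By (K3) for the
trivial group, $\kappa=\sum f_{i*}e(L_i)$ has the required properties.
\end{proof}

\section{A model for the quotient}\label{sect.model}

We need a $G$-variety whose equivariant $K$-theory is torsion-free, and
on which every abelian subgroup of $G$ occurs as a stabilizer over a
\emph{smooth} point of the quotient. We assume $G\ne1$.

\begin{prop}\label{prop.model}
There are a smooth projective variety $Y$ with a faithful $G$-action, a
$G$-stable open subset $Y^\circ$ whose complement has codimension at
least two, and a finite $G$-stable subset $S\subset Y^\circ$, such that:
\begin{itemize}
\item[\upshape(a)] $\bbC(Y)^G$ is stably isomorphic to $\bbC(G)$.
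\item[\upshape(b)] Every abelian subgroup of $G$ is the stabilizer of a
point of $S$.
\item[\upshape(c)] Near each point of $Y^\circ$ there are analytic
coordinates in which the stabilizer is a diagonal group
$\mu_{e_1}\times\dots\times\mu_{e_d}$. The variety $Y^\circ/G$ is smooth,
and the branch locus in it is a divisor with simple normal crossings.
\item[\upshape(d)] $K_G^0(Y)$ is torsion-free, and the map
$H^3(G,\bbZ)\lra H_G^3(Y,\bbZ)$ is an isomorphism.
\end{itemize}
\end{prop}

\begin{proof}
Let $V=\bbC[G]\oplus\bbC[G]$, $d=\dim V$, and $Y_0=\bbP(V\oplus\bbC)$. No
non-trivial element of $G$ fixes a divisor of $Y_0$ pointwise. For each
abelian subgroup $A$ choose a point $y_A\in V\subset Y_0$ with stabilizer
exactly $A$, in such a way that these points lie in distinct orbits. We
obtain $Y$ by modifying $Y_0$ over these orbits, so (a) will be clear.

Fix $A$. Choose affine coordinates on $V$ which vanish at $y_A$ and are
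eigenvectors for $A$. They make $V$ a toric variety on which $A$ acts
through the torus. Blow up $y_A$. We get a smooth toric variety and a
torus-fixed point, with toric coordinates $z_1,\dots,z_d$, such that
\begin{equation}\label{e.over}
\text{the divisor $z_1=0$ lies over $y_A$.}
\end{equation}
Let $w_1,\dots,w_d$ be the characters by which $A$ acts on these
coordinates. They generate the character group $\widehat A$.

Given any such point and any $j\ne1$, blow up the intersection of the
toric divisors $z_1=0$ and $z_j=0$. This center is a smooth projective
toric variety lying over $y_A$. There are two torus-fixed points over the
given one. Their coordinates are obtained by replacing $(z_1,z_j)$ with
$(z_1,z_j/z_1)$ or with $(z_1/z_j,z_j)$, and both satisfy \eqref{e.over}.
We can therefore perform either of the operations
\[ w_j\longmapsto w_j-w_1\,,\qquad w_1\longmapsto w_1-w_j \]
as often as we like. Since $\widehat A$ is finite, the inverse of each
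operation is one of its iterates. The corresponding elementary matrices
generate $\operatorname{SL}_d(\bbZ)$. Applying the theorem on elementary
divisors to the kernel of $\bbZ^d\lra\widehat A$, we see that after
finitely many steps we reach a point $s_A$ at which
$\widehat A=\langle w_1\rangle\oplus\dots\oplus\langle w_d\rangle$. At
this point $A$ acts as a full diagonal group
$\mu_{e_1}\times\dots\times\mu_{e_d}$.

Carry out these blow-ups $G$-equivariantly over the orbit of $y_A$, for
every $A$. Let $Y$ be the resulting variety, and let $S$ be the union of
the orbits of the points $s_A$. Let $Y^\circ$ be the preimage of the
smooth locus of the normal variety $Y/G$. Its complement has codimension
at least two, and it contains $S$. Part (b) holds by construction.

(c) By the Chevalley--Shephard--Todd theorem, the stabilizer of a point
$y\in Y^\circ$ is generated by reflections. A divisor fixed pointwise by
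a non-trivial element of $G$ must be exceptional for $Y\lra Y_0$. Hence
the stabilizer of $y$ is trivial unless, after translating by $G$, the
point $y$ lies over some $y_A$. In that case the stabilizer is contained
in $A$ and is diagonal in toric coordinates. Being generated by
reflections, it has the stated form. Locally the quotient map is
$(z_i)\mapsto(z_i^{e_i})$, and the branch locus is the union of the
coordinate hyperplanes with $e_i>1$.

It remains to see that these hyperplanes belong to distinct irreducible
components of the branch locus. If $g\in G$ takes one exceptional divisor
over $y_A$ to another, then $g$ fixes $y_A$. So $g\in A$, and $g$
preserves every toric divisor. This proves (c).

(d) Both assertions hold for $Y_0$, by (K2) and the projective bundle
formula. Consider one of the blow-ups $Y_{i+1}\lra Y_i$, with center $C$
and exceptional divisor $E$. Both $C$ and $E$ are induced from
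$A$-varieties as in (K2). Thus $K_G^{-1}(E)=0$, and the Mayer--Vietoris
sequence reads
\[ 0\lra K_G^0(Y_i)\lra K_G^0(Y_{i+1})\oplus K_G^0(C)\lra K_G^0(E)\,. \]
The outer groups are torsion-free, so $K_G^0(Y_{i+1})$ is torsion-free.
The blow-up formula gives
$H_G^3(Y_{i+1},\bbZ)=H_G^3(Y_i,\bbZ)\oplus H_G^1(C,\bbZ)$. The last
summand is zero, because the components of $C$ are simply connected and
$G$ is finite.
\end{proof}

For the next two sections we fix $Y$, $Y^\circ$ and $S$. Let
$U\subset Y^\circ/G$ be the image of the locus where $G$ acts freely.
There is a smooth projective variety $X$ containing $Y^\circ/G$ as a
dense open subset, such that $R=X\setminus U$ is a divisor with simple
normal crossings. This follows from resolution of singularities in the
form which leaves the simple normal crossing locus unchanged
\cite[Theorem~10.45]{kollar}. We denote the natural map by
\[ q\colon Y^\circ\lra X\,, \]
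and we put $\Sigma=q(S)$.

\section{The class of a pairing}\label{sect.class}

Let $\varphi$ be a pairing on $G$. Its restrictions to the stabilizers of
the points of $S$, which are abelian, define a class
\[ \varphi_S\in H_G^2(S)=\bigoplus_{s\in S/G}H^2(G_s)\,. \]

\begin{prop}\label{prop.class}
There is a class $z\in H^3(X,\Sigma)$ such that
$q^*z=-\partial\varphi_S$ in $H_G^3(Y^\circ,S)$.
\end{prop}

We begin by constructing a class supported on $R$. For each point of
$\Sigma$ choose a preimage $s\in S$ and a small polydisc around $s$ in
the coordinates of Proposition~\ref{prop.model}(c). Its image in $X$ is
again a polydisc. Let $W$ be the union of these images, which we may
assume to be disjoint.

Let $\calY=Y^\circ\times_GEG$ be the Borel construction, and let
$\calU,\calW\subset\calY$ be the preimages of $U$ and $W$. Then
$H^2(\calW)=H_G^2(S)$ and $H^2(\calW\cap\calU)=H^2(W\cap U)$. The
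component of $W\cap U$ belonging to $s$ is homotopy equivalent to a torus
$(S^1)^k$, and its monodromy $\bbZ^k\lra G_s$ is surjective. On this
component the restriction map
\begin{equation}\label{e.inj}
H^2(\calW)\lra H^2(W\cap U)
\end{equation}
is the pull-back of alternating forms from $G_s$ to $\bbZ^k$. In
particular, \eqref{e.inj} is injective. Let $\beta_W$ be the image of
$\varphi_S$ under this map.

\begin{lem}\label{lem.support}
There is a class $z_R\in H^3(X,U)$ such that
\begin{itemize}
\item[\upshape(a)] $q^*z_R=0$ in $H^3(\calY,\calU)$, and
\item[\upshape(b)] the restriction of $z_R$ to $H^3(W,W\cap U)$ is
$\partial\beta_W$.
\end{itemize}
\end{lem}

\begin{proof}
Let $R_i^\circ$ be a connected component of $R^\circ$, and let
$N_i\subset U$ be the bundle of small normal circles over it. The
$G$-covering of $U$ defines a homomorphism $\rho_i\colon\pi_1(N_i)\lra G$,
up to conjugation. The class $\gamma_i$ of a positive normal circle is
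central in $\pi_1(N_i)$. Put $g_i=\rho_i(\gamma_i)$. By (P1), the map
\[ \ell\longmapsto\varphi\bigl(g_i,\rho_i(\ell)\bigr) \]
is a character of $\pi_1(N_i)$. It kills $\gamma_i$ by (P2), and it does
not depend on the choice of $\rho_i$ by (P3). It therefore defines a
class $\chi_i\in H^1(R_i^\circ)$.

Near a general point of a component of $\Sing R$, the loops around the
two branches $R_i$ and $R_j$ have commuting monodromies $g$ and $h$. Then
\[ \chi_i(\ell_{ij})+\chi_j(\ell_{ji})=\varphi(g,h)+\varphi(h,g)=0\,. \]
By (R1) there is a unique class $z_R$ with $\res(z_R)=(\chi_i)$.

(a) Suppose $R_i^\circ$ meets $Y^\circ/G$. The ramification index of $q$
over $R_i^\circ$ is the order $e$ of $g_i$. By (R3), the residue of
$q^*z_R$ along $q^{-1}(R_i^\circ)$ is $q^*(e\chi_i)$. This is zero, since
$e\,\varphi(g_i,h)=\varphi(g_i^e,h)=0$ for every $h\in C_G(g_i)$. Now
apply the equivariant form of \eqref{e.res}.

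(b) Let $\ell$ be a loop in $R_i^\circ\cap W$, and lift it to $N_i$. By
(R2) and the definition of $\beta_W$, the value of
$\res(\partial\beta_W)$ on $\ell$ is
$\varphi(g_i,\rho_i(\ell))=\chi_i(\ell)$. The two classes thus have the
same residue, and they are equal by \eqref{e.res}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.class}]
We work with singular cochains with values in $\QZ$, and we denote their
differential by $d$. Represent $z_R$ by a cocycle $\zeta$ on $X$ which
vanishes on $U$. The components of $W$ are contractible, so there is a
$2$-cochain $\eta$ on $X$ such that $\zeta=d\eta$ on $W$. Define
\[ z=[\zeta-d\eta]\in H^3(X,W)=H^3(X,\Sigma)\,. \]

The restriction of $\eta$ to $W\cap U$ is a cocycle, and $\partial$ takes
its class to the restriction of $z_R$. Since $H^2(W)=0$, this map
$\partial$ is injective. By Lemma~\ref{lem.support}(b), the class of
$\eta$ on $W\cap U$ is therefore $\beta_W$.

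By Lemma~\ref{lem.support}(a), $q^*\zeta=d\theta$ for some cochain
$\theta$ on $\calY$ which vanishes on $\calU$. Then
\[ q^*(\zeta-d\eta)=d(\theta-q^*\eta)\,. \]
The left side vanishes on $\calW$. Hence $\theta-q^*\eta$ restricts to a
cocycle on $\calW$, and its class $\psi\in H^2(\calW)$ satisfies
$q^*z=\partial\psi$. The image of $\psi$ under \eqref{e.inj} is
$-\beta_W$. Since that map is injective, $\psi=-\varphi_S$.
\end{proof}

\section{The obstruction to retract rationality}\label{sect.criterion}

We now combine the results of the last three sections.

\begin{proof}[Proof of Theorem~\ref{thm4}]
Assume that $\bbC(G)$ is retract rational. By
Proposition~\ref{prop.model}(a) and \ref{prel.retract}, $X$ has a
decomposition of the diagonal. Let $\varphi$ be a pairing on $G$, and let
$z$ be as in Proposition~\ref{prop.class}. Put
\[ x=\delta z\in H^4(X,\Sigma;\bbZ)=H^4(X,\bbZ)\,. \]
This is a torsion class.

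Resolve the closure of the graph of $q$ equivariantly. We obtain a smooth
projective $G$-variety $Y'$, an equivariant morphism
$\pi\colon Y'\lra Y$ which is an isomorphism over $Y^\circ$, and a
$G$-invariant morphism $f\colon Y'\lra X$ extending $q$. We regard $S$ as
a subset of both $Y$ and $Y'$.

By (K3), the classes $\pi_*f^*z$ and $-\partial\varphi_S$ in
$H_G^3(Y,S)$ have the same restriction to $(Y^\circ,S)$. The complement
of $Y^\circ$ has codimension at least two, so $H_G^3(Y,Y^\circ)=0$ and
restriction is injective. Thus $\pi_*f^*z=-\partial\varphi_S$. Applying
$\delta$, we get
\begin{equation}\label{e.key}
\pi_*f^*x=\pm\,\partial(\delta\varphi_S)
\qquad\text{in }H_G^4(Y,S;\bbZ)\,.
\end{equation}

We claim that the left side of \eqref{e.key} is zero. Choose a lift
$\kappa$ of $x$ as in Proposition~\ref{prop.torsion}. Since $\Sigma$ is
finite, $\ku^4(X,\Sigma)=\ku^4(X)$, and $K^0(X,\Sigma)$ injects into
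$K^0(X)$. So we may view $\kappa$ as a relative class, and its image
$\overline\kappa\in K^0(X,\Sigma)$ is torsion. As $f$ is $G$-invariant,
we can form the torsion element
\[ \pi_*f^*\overline\kappa\in K_G^0(Y,S)\,. \]
Now $K_G^{-1}(S)=0$, so $K_G^0(Y,S)$ is a subgroup of $K_G^0(Y)$. The
latter group is torsion-free by Proposition~\ref{prop.model}(d). Hence
$\pi_*f^*\overline\kappa=0$. By (K3), the class
$\pi_*f^*\kappa\in\ku^4(Y_\calE,S_\calE)$ has zero image in
$K^0(Y_\calE,S_\calE)$, and by (K1) it is itself zero. Its image in
integral cohomology is $\pi_*f^*x$. This proves the claim.

It follows from \eqref{e.key} that $\delta\varphi_S\in H_G^3(S,\bbZ)$
extends to a class in $H_G^3(Y,\bbZ)$. By
Proposition~\ref{prop.model}(d), it comes from $H^3(G,\bbZ)$. For a
finite group, $\delta$ is an isomorphism in positive degrees. So there is
a class $\beta\in H^2(G)$ which agrees with $\varphi$ on the stabilizer
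of every point of $S$. By Proposition~\ref{prop.model}(b), every
commuting pair lies in such a stabilizer. Thus $\varphi$ is the pairing
defined by $\beta$.
\end{proof}

\begin{remark}
The proof uses retract rationality only through \eqref{e.diagonal}. So if
$G$ has a pairing which is not cohomological, then $X$ has no
decomposition of the diagonal.
\end{remark}

\section{Generic crossed products}\label{sect.crossed}

Let $n=|G|\ge2$. We first identify $Z_G$ with the field of invariants of
a finite linear group. Let $(\QZ)^G$ be the group of functions
$G\lra\QZ$, on which $G$ acts by left translation. Put
\[ \widetilde\Gamma=(\QZ)^G\rtimes G\,,\qquad
\Gamma=\widetilde\Gamma/\{\text{constant functions}\}\,. \]
By means of the map $t\mapsto e^{2\pi it}$, we regard
$\widetilde\Gamma$ as a group of monomial $n\times n$ matrices, and
$\Gamma$ as its image in $\operatorname{PGL}_n$.

If $m$ is a positive multiple of $n$, define finite subgroups
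$\widetilde\Gamma_m$ and $\Gamma_m$ in the same way, with $\QZ$ replaced
by $\frac1m\bbZ/\bbZ$. Then $\Gamma_m=T_m\rtimes G$, where $T_m$ is the
diagonal subgroup, and $\Gamma$ is the directed union of the $\Gamma_m$.

\begin{lem}\label{lem.finite}
For every positive multiple $m$ of $n$, the fields $Z_G$ and
$\bbC(\Gamma_m)$ are stably isomorphic.
\end{lem}

\begin{proof}
The group $\Gamma_m$ acts faithfully on the space of $n\times n$ matrices
by conjugation. The function field of this space is $\bbC(F)$, where
$F=\bbZ[G\times G]$. A monomial is $T_m$-invariant if and only if its
exponent lies in the preimage $F_m\subset F$ of $mI$. So the field of
$\Gamma_m$-invariants is $\bbC(F_m)^G$.

The extension $0\to M_G\to F_m\to mI\to0$ is the pull-back of
$0\to M_G\to F\to I\to0$ under multiplication by $m$. It splits, because
$n$ kills $\operatorname{Ext}^1_G(I,M_G)$. Hence $\bbC(F_m)\simeq L(I)$,
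where $L=\bbC(M_G)$. Finally, $L(I)$ is the function field of the
projective space of $L[G]$, and $G$ acts semilinearly on the vector space
$L[G]$. By Galois descent, $L(I)^G$ is rational over $L^G=Z_G$.
\end{proof}

We write $\bar x$ for the image of $x\in\Gamma$ in $G$. If $x,y\in\Gamma$
commute, let $c(x,y)\in\QZ$ be the commutator of their lifts to
$\widetilde\Gamma$. This is a cohomological pairing on $\Gamma$. We use
the same letter for the corresponding map
$c\colon H_2(\Gamma,\bbZ)\lra\QZ$.

\begin{lem}\label{lem.c}
Let $g,h\in G$ be commuting elements, and let $B=\langle g,h\rangle$.
\begin{itemize}
\item[\upshape(a)] The values of $c$ on the commuting pairs of $\Gamma$
lying over $(g,h)$ are precisely the elements of $\QZ$ killed by $|B|$.
\item[\upshape(b)] The map $H_2(\Gamma,\bbZ)\lra H_2(G,\bbZ)\oplus\QZ$,
given by the projection and by $c$, is injective.
\end{itemize}
\end{lem}

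\begin{proof}
(a) The commutator of $(u,g)$ and $(v,h)$ in $\widetilde\Gamma$ is the
function $(1-h)u+(g-1)v$. The elements $g-1$ and $h-1$ generate the
augmentation ideal of $B$. So the functions of this form are exactly
those whose sum over each $B$-orbit in $G$ is zero. A constant function
has this property if and only if it is killed by $|B|$.

(b) The $G$-module $(\QZ)^G$ is induced, so its higher $G$-homology
vanishes. It is also a divisible torsion group, so its exterior square is
zero. By the Hochschild--Serre spectral sequence, the map
$H_2(\widetilde\Gamma,\bbZ)\lra H_2(G,\bbZ)$ is injective. The assertion
now follows from the exact sequence
$H_2(\widetilde\Gamma,\bbZ)\lra H_2(\Gamma,\bbZ)\stackrel{c}{\lra}\QZ$ of
the central extension.
\end{proof}

The next statement is known, in the language of lattices, from the work
of Saltman and Barge \cite{saltman87, barge89}. We include the short
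proof.

\begin{lem}\label{lem.nonbicyclic}
If a Sylow $p$-subgroup of $G$ is not abelian of rank at most two, then
$B_0(\Gamma_m)\ne0$.
\end{lem}

\begin{proof}
A subgroup of $G$ generated by two commuting elements has order dividing
$n/p$. By Lemma~\ref{lem.c}(a), the class $(n/p)\,c\in H^2(\Gamma_m)$
lies in $B_0(\Gamma_m)$. If it were zero, the character
$t\mapsto(n/p)\,t$ of the group $\frac1m\bbZ/\bbZ$ of constant functions
would extend to $\widetilde\Gamma_m$. But a character of
$\widetilde\Gamma_m$ is $G$-invariant on functions, so there it has the
form $u\mapsto k\sum_gu(g)$ for some $k\in\bbZ$. This gives
$n/p\equiv kn\pmod m$, which is impossible since $n$ divides $m$.
\end{proof}

Now suppose that $G$ has a Sylow $p$-subgroup
$P=\langle g\rangle\times\langle h\rangle$, where $g$ and $h$ have orders
$p^a$ and $p^b$, with $a\ge b\ge1$. Then $\Lambda^2P$ is cyclic of order
$p^b$. For $u,v\in P$ define $\det(u,v)\in\bbZ/p^b$ by
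$u\wedge v=\det(u,v)\,g\wedge h$. Let $\Delta\subset(\bbZ/p^b)^*$ be the
group of scalars by which $N_G(P)$ acts on $\Lambda^2P$.

\begin{prop}\label{prop.crossed}
If $\Delta\ne(\bbZ/p^b)^*$, then for some $m$ the group $\Gamma_m$ has a
pairing which is not cohomological.
\end{prop}

\begin{proof}
Put $N=|P|=p^{a+b}$. If $x$ and $y$ are commuting $p$-elements of
$\Gamma$, then $c(x,y)=k/N$ for some $k\in\bbZ/N$, by
Lemma~\ref{lem.c}(a). Call the pair $(x,y)$ \emph{full} if $k$ is prime
to $p$. In that case the same lemma shows that
$\langle\bar x,\bar y\rangle$ is a Sylow $p$-subgroup of $G$. After
conjugating, we may assume that it is $P$. Then $\det(\bar x,\bar y)$ is
a unit, and we define
\[ \lambda(x,y)=k\cdot\det(\bar x,\bar y)^{-1}
\in(\bbZ/p^b)^*/\Delta\,. \]
This does not depend on the conjugation used. It is invariant under
simultaneous conjugation, and $\lambda(y,x)=\lambda(x,y)$.

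The main point is that $\lambda(x,y)$ depends only on $x$. To see this,
let $(x,y)$ and $(x,y')$ be full pairs. The group generated by $x$, $y$
and $y'$ is finite, and $x$ is central in it. After conjugating $y'$
inside this group, we may assume that the three elements generate a
$p$-group. We may also assume that $\langle\bar x,\bar y\rangle=P$. Then
$\bar y'\in P$, so $y'=x^iy^jt$, where $t$ commutes with $x$ and
$\bar t=1$. Therefore
\[ c(x,y')=j\,c(x,y)+c(x,t)\,,\qquad
\det(\bar x,\bar y')=j\det(\bar x,\bar y)\,. \]
The order of $\bar x$ divides $p^a$, so $p^a\,c(x,t)=0$ by
Lemma~\ref{lem.c}(a). Writing $c(x,y')=k'/N$, we get
$k'\equiv jk\pmod{p^b}$. Hence $\lambda(x,y')=\lambda(x,y)$.

Denote the $p$-part of an element $x\in\Gamma$ by $x_p$. For a commuting
pair $(x,y)$ put
\[ \varphi(x,y)=\begin{cases}
(N/p)\,c(x_p,y_p)&\text{if $(x_p,y_p)$ is full and
$\lambda(x_p,y_p)=1$,}\\
0&\text{otherwise.}
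\end{cases} \]
Conditions (P2) and (P3) are clear. Note that $(N/p)\,c(x_p,y_p)=0$
whenever $(x_p,y_p)$ is not full. By the previous paragraph, the function
$\varphi(x,\,\cdot\,)$ is therefore either identically zero, or equal on
all of $C_\Gamma(x)$ to
\[ y\longmapsto(N/p)\,c(x_p,y_p)=(N/p)\,c(x_p,y)\,. \]
In both cases it is a homomorphism. So $\varphi$ is a pairing on
$\Gamma$.

Choose an integer $r$, prime to $p$, whose class modulo $p^b$ is not in
$\Delta$. For $i\in\{0,1,r\}$, Lemma~\ref{lem.c}(a) provides a commuting
pair $(x_i,y_i)$ over $(g,h)$ with $c(x_i,y_i)=i/N$. Passing to
$p$-parts, we may assume that $x_i$ and $y_i$ are $p$-elements. The pair
$(x_0,y_0)$ is not full, while $\lambda(x_1,y_1)=1$ and
$\lambda(x_r,y_r)\ne1$. Thus
\begin{equation}\label{e.values}
\varphi(x_r,y_r)-r\,\varphi(x_1,y_1)+(r-1)\,\varphi(x_0,y_0)
=-r/p\ne0\,.
\end{equation}
On the other hand, Lemma~\ref{lem.c}(b) gives
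\[ x_r\wedge y_r-r\,(x_1\wedge y_1)+(r-1)\,(x_0\wedge y_0)=0
\qquad\text{in }H_2(\Gamma,\bbZ)\,. \]
Homology commutes with directed unions, so this relation already holds in
$H_2(\Gamma_m,\bbZ)$ for some $m$. By \eqref{e.values}, the restriction
of $\varphi$ to $\Gamma_m$ is not cohomological.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Suppose $Z_G$ is retract rational. By Lemma~\ref{lem.finite}, so is every
$\bbC(\Gamma_m)$. By Lemma~\ref{lem.nonbicyclic},
$P\simeq\bbZ/p^a\times\bbZ/p^b$ with $a\ge b\ge1$. By
Proposition~\ref{prop.crossed} and Theorem~\ref{thm4},
$\Delta=(\bbZ/p^b)^*$. Since $P$ is abelian, $\Delta$ is a quotient of
$N_G(P)/P$, so its order is prime to $p$. This forces $b=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
(a) Since $n\ge3$, it is divisible by $4$ or by an odd prime $p$. In the
first case the Sylow $2$-subgroup does not have the form required by
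Theorem~\ref{thm1}. In the second case $G$ acts trivially on its Sylow
$p$-subgroup, while $\bbF_p^*\ne1$.

(b) If $p$ is odd, a group of odd order cannot surject onto $\bbF_p^*$.
So the condition is necessary by Theorem~\ref{thm1}. It is sufficient by
Kang's theorem \cite[Theorem~6.6]{kang}.
\end{proof}

\begin{remark}
Theorem~\ref{thm1} gives only a necessary condition. It says nothing
about $G=\bbZ/2^a\times\bbZ/2$ or $G=S_3\times S_3$, where the target of
$\lambda$ is trivial. The second example also shows that the pairing we
constructed need not extend from a Sylow subgroup to the whole group. In
particular, we make no claim about the center of the generic division
algebra.
\end{remark}

\section{Groups of order 64}\label{sect.64}

Let $H$ be the group of upper unitriangular $3\times3$ matrices over
$\bbF_4$. It has order $64$. Its center $Z$ equals its commutator
subgroup and has order $4$, and $V=H/Z\simeq\bbF_4^2$. Two elements of
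$H$ commute if and only if their images in $V$ are linearly dependent
over $\bbF_4$.

\begin{prop}\label{prop.64}
The group $H$ has a pairing which is not cohomological. Moreover,
$B_0(H)=0$.
\end{prop}

\begin{proof}
There are five $\bbF_4$-lines $L\subset V$. For each of them choose
elements $x_L,y_L\in H$ whose images form an $\bbF_2$-basis of $L$. These
elements commute. Let $u_L$ be the image of $x_L\wedge y_L$ in
$H_2(V,\bbZ)=\Lambda^2_{\bbF_2}V$.

Let $\omega$ generate $\bbF_4^*$. Let $L_t$ be the line through $(1,t)$
and $L_\infty$ the line through $(0,1)$, and abbreviate $u_{L_t}$ to
$u_t$. Expanding $(1,t)\wedge(\omega,\omega t)$ for $t\ne0$, we find
\[ u_t=u_0+u_\infty+b(t)\,,\qquad
b(t)=(1,0)\wedge(0,\omega t)+(0,t)\wedge(\omega,0)\,. \]
The map $b$ is additive and injective, and its image meets the span of
$u_0$ and $u_\infty$ only in zero. It follows that the five vectors $u_L$
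span a space of dimension $4$, and that $\sum_Lu_L=0$.

We use Ganea's exact sequence \cite{ganea}
\begin{equation}\label{e.ganea}
Z\otimes V\lra H_2(H,\bbZ)\lra\Lambda^2_{\bbF_2}V\lra Z\lra0\,,
\end{equation}
in which the first map takes $z\otimes\bar x$ to $z\wedge x$. The image
of $H_2(H,\bbZ)$ has dimension $6-2=4$, so it is spanned by the $u_L$.
Hence $H_2(H,\bbZ)$ is generated by the classes of commuting pairs, that
is, $B_0(H)=0$.

For a commuting pair $(x,y)$, let $\varphi(x,y)=1/2$ if the images of $x$
and $y$ form an $\bbF_2$-basis of $L_0$, and let $\varphi(x,y)=0$
otherwise. Conditions (P2) and (P3) are clear. If the image $\bar x$ of
$x$ is a non-zero vector of $L_0$, then $C_H(x)$ is the preimage of
$L_0$, and $\varphi(x,\,\cdot\,)$ is the projection onto
$L_0/\bbF_2\bar x\simeq\frac12\bbZ/\bbZ$. For every other $x$ we have
$\varphi(x,\,\cdot\,)=0$. So $\varphi$ is a pairing.

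By \eqref{e.ganea}, the class $\sum_Lx_L\wedge y_L$ is a sum of classes
$z\wedge x$ with $z\in Z$. The pairing $\varphi$ vanishes on all such
pairs $(z,x)$, whereas $\sum_L\varphi(x_L,y_L)=1/2$. Thus $\varphi$ is
not cohomological.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
By Proposition~\ref{prop.64} and Theorem~\ref{thm4}, $\bbC(H)$ is not
retract rational. By \cite[Theorem~1.10]{chkk}, if $G$ has order $64$ and
$B_0(G)=0$, then $\bbC(G)$ is rational unless $G$ is one of the five
groups in question. So $H$ is one of them. By
\cite[Proposition~6.3]{chkk}, the fields $\bbC(G)$ of the five groups are
rational extensions of one and the same field; see also
\cite[Section~3]{hoshi}. Hence none of them is retract rational.
\end{proof}

\section{Multiplicative invariant fields}\label{sect.mult}

To prove Theorem~\ref{thm2} we need to pass from a subgroup
$\bbZ/p\times\bbZ/p$ to an arbitrary group containing it. For this
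purpose we define a transfer for pairings.

Let $K$ be a subgroup of a finite group $\Pi$, and let $\varphi$ be a
pairing on $K$. A commuting pair $(x,y)$ in $\Pi$ defines an action of
$\bbZ^2$ on $\Pi/K$. In each orbit choose a coset $\gamma K$, and choose
a positively oriented basis of its stabilizer in $\bbZ^2$. Let $u$ and
$v$ be the images of the two basis vectors in $\Pi$. Put
\begin{equation}\label{e.transfer}
(\Tr\varphi)(x,y)=\sum_{\text{orbits}}
\varphi(\gamma^{-1}u\gamma,\,\gamma^{-1}v\gamma)\,.
\end{equation}
The sum does not depend on the choices, since $\varphi$ is invariant
under conjugation and is an alternating bilinear form on every abelian
subgroup.

\begin{lem}\label{lem.transfer}
$\Tr\varphi$ is a pairing on $\Pi$.
\end{lem}

\begin{proof}
Condition (P3) is clear. Exchanging $x$ and $y$ reverses the orientation
of $\bbZ^2$. If $x=y$, then the two arguments of each term of
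\eqref{e.transfer} generate a cyclic group. This gives (P2).

To prove (P1), fix $x$ and put $C=C_\Pi(x)$. The group $C$ acts on the
set $\Omega$ of $\langle x\rangle$-orbits in $\Pi/K$. For each
$o\in\Omega$ choose $\gamma_o$ with $\gamma_oK\in o$, in such a way that
the representatives for each $C$-orbit in $\Omega$ lie in a single coset
$C\gamma$. Let $e_o=|o|$. Then the element
$x_o=\gamma_o^{-1}x^{e_o}\gamma_o$ of $K$ depends only on the $C$-orbit
of $o$.

For $y\in C$ choose an integer $i$ such that
\[ k(y,o)=\gamma_{yo}^{-1}\,x^{-i}y\,\gamma_o \]
lies in $K$. This element centralizes $x_o$ and is well defined modulo
$\langle x_o\rangle$. Moreover,
$k(yy',o)\equiv k(y,y'o)\,k(y',o)$ modulo $\langle x_o\rangle$. Hence
\[ y\longmapsto\sum_{o\in\Omega}\varphi\bigl(x_o,k(y,o)\bigr) \]
is a homomorphism on $C$. Group the terms of this sum according to the
cycles of $y$ on $\Omega$. A cycle of length $l$ through $o$ contributes
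$\varphi(x_o,k(y^l,o))$, where $k(y^l,o)=\gamma_o^{-1}x^{-j}y^l\gamma_o$
for some $j$. The vectors $(e_o,0)$ and $(-j,l)$ form a positively
oriented basis of the stabilizer of $\gamma_oK$. So this homomorphism is
$(\Tr\varphi)(x,\,\cdot\,)$.
\end{proof}

\begin{prop}\label{prop.induce}
Let $B$ be an abelian subgroup of $G$, let $A_0$ be a finite $B$-module,
and let $A=\bbZ[G]\otimes_{\bbZ[B]}A_0$. If $A_0\rtimes B$ has a pairing
which is not cohomological, then so does $A\rtimes G$.
\end{prop}

\begin{proof}
Put $\Pi_0=A_0\rtimes B$, $K=A\rtimes B$ and $\Pi=A\rtimes G$, so that
$\Pi_0\subset K\subset\Pi$. The projection of
$A=\bigoplus_{\gamma\in G/B}\gamma A_0$ onto $A_0$ defines a retraction
$\sigma\colon K\lra\Pi_0$. Let $\varphi_0$ be a pairing on $\Pi_0$ which
is not cohomological, and let $\varphi=\Tr(\sigma^*\varphi_0)$.

Let $x,y\in\Pi_0$ be commuting elements. They act on $\Pi/K=G/B$ through
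their images $\bar x,\bar y\in B$, and we may take the representatives
$\gamma$ in \eqref{e.transfer} to lie in $G$. The trivial coset
contributes $\varphi_0(x,y)$. If $\gamma\notin B$, then $\sigma$ kills
$\gamma^{-1}A_0$, so the corresponding term depends only on $\bar x$ and
$\bar y$. Thus the pairing $\varphi|_{\Pi_0}-\varphi_0$ is pulled back
from the abelian group $B$, and is therefore cohomological. It follows
that $\varphi|_{\Pi_0}$ is not cohomological, and hence neither is
$\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
(a) $\Rightarrow$ (b) is Kang's theorem \cite[Theorem~6.6]{kang}.

(b) $\Rightarrow$ (c): Choose a surjection from a non-zero free
$\bbZ[G]$-module $F$ of finite rank onto the character group of $A$, and
let $M$ be its kernel. Take a $\bbZ$-basis of $F$ which is permuted by
$G$, and use it as a system of coordinates on a vector space. This gives
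a faithful representation of $A\rtimes G$ in which $A$ acts diagonally.
Its field of invariants is $\bbC(M)^G$.

(c) $\Rightarrow$ (a): Suppose a Sylow $p$-subgroup $P$ of $G$ is not
cyclic. If $P$ is a generalized quaternion group, then (c) fails for
$A=T_m$, by Lemma~\ref{lem.nonbicyclic}. Otherwise $G$ contains a
subgroup $B\simeq\bbZ/p\times\bbZ/p$. There is a finite $B$-module $A_0$
such that $A_0\rtimes B$ has a pairing which is not cohomological. For
odd $p$ this is Proposition~\ref{prop.crossed}, applied to the group $B$.
For $p=2$ it is Proposition~\ref{prop.64}, since
$H\simeq\bbF_4^2\rtimes\bbF_4$. Let $A$ be the induced module. By
Proposition~\ref{prop.induce} and Theorem~\ref{thm4},
$\bbC(A\rtimes G)$ is not retract rational.
\end{proof}

\end{document}
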